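\documentclass[11pt]{amsart}
\usepackage{amssymb, latexsym}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rmk}[equation]{Remark}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tL}{\widetilde L}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
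\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Langlands Classification over $2$-dimensional Local Fields]
{Langlands Classification for Simple Groups\\ over $2$-dimensional Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F=K((t))$, where $K$ is a $p$-adic field, and let $\bG$ be a split, almost simple, simply connected group. We classify the irreducible representations of $\bG(F)$ in the category of Gaitsgory and Kazhdan. We do the same for its Kac-Moody central extension, at every level that is not a finite order twist of the critical level. An irreducible representation corresponds to a polar element of the loop algebra, a point of the building, and a representation of a cover of a reductive group over $K$ satisfying a temperedness condition. Then we determine the representations detected by the double Iwahori subgroup, and compare the classification in depth zero with Langlands parameters in the dual Kac-Moody group.
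\end{abstract}

\maketitle

\section*{Introduction}

The Langlands classification describes the irreducible representations of a reductive $p$-adic group in terms of tempered representations of its Levi subgroups \cite{Si}. It is also what reduces the local Langlands correspondence to the tempered case. A representation theory over a $2$-dimensional local field $F=K((t))$, with $K$ a $p$-adic field, needs a theorem of this kind. The difficulty is that $\bG(F)$ is not locally compact.

There have been two approaches to these groups. Kapranov \cite{Ka} used the rank one integral structure $K[[t]]$ and found an action of the double affine Hecke algebra on a principal series. Gaitsgory and Kazhdan \cite{GK1,GK2} then defined an abelian category of representations of $\bG(F)$, and of its central extension, on pro-vector spaces. The other approach uses the rank two integral structure. It led to the Hecke algebras of $SL_2$ constructed by Kim and Lee \cite{KL} and by Lee \cite{Le}; see \cite{Ma} for recent work on $GL_n$. In \cite{Le}, Lee asked for the representations behind these algebras, for a treatment of general groups, and for a link between the two approaches.

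Few irreducible representations have been described so far. Gaitsgory and Kazhdan \cite{GK3} proved that a cuspidal representation of $SL_2(K)$ induces irreducibly to $SL_2(F)$. Braverman and Kazhdan \cite{BK} constructed cuspidal representations of $PGL_2(F)$ and $GL_2(F)$ of every depth, and characterized them under additional hypotheses. On the side of Hecke algebras, Vasserot \cite{Va} classified simple integrable modules of double affine Hecke algebras by means of perverse sheaves. To our knowledge, no classification of all irreducible representations was available even for $SL_2$.

We give such a classification for every split, almost simple, simply connected $\bG$ (Theorem \ref{thm-main}). For the group $\bG(F)$ itself it is a bijection
\[ \{\text{irreducible representations}\}/\!\cong \quad \longleftrightarrow \quad \{(\xi,x,\tau)\}/\text{conjugacy}. \]
Here $\xi$ is a semisimple element of the Lie algebra whose eigenvalues involve only negative powers of $t$, and $x$ is a point of the building adapted to $\xi$. The pair $(\xi,x)$ determines a reductive group over $K$ with a metaplectic cover, and $\tau$ is an irreducible tempered representation of this cover. The representation attached to $(\xi,x,\tau)$ is the unique irreducible subrepresentation of an explicit induced representation. We assume neither admissibility nor cuspidality, and there is no condition on the depth or on $p$. The same bijection holds for the central extension at all levels on the same side of the critical line as the trivial level. With a modified notion of temperedness, it holds at every level except the finite order twists of the critical one.

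The point $x$ plays the role of the real parameter in the classical theorem. To each pair $(\xi,x)$ we attach a normalized Jacquet functor. When $x$ moves by a vector $\lambda$, the exponents move by $s\lambda$, where $s$ measures the distance from the critical level. The triple of an irreducible representation is found by minimizing the length of the exponents over the building, and Casselman's criterion for temperedness is exactly the condition for a local minimum. A separate argument, based on the finiteness of nilpotent orbits, shows that the simple objects we construct are spaces of vectors and not merely formal projective systems.

Several of our tools are adapted from $p$-adic groups. The subgroups attached to $(\xi,x)$ are modelled on those of Yu \cite{Yu}, and polar data for loop algebras appear in the work of Ng\^o and Yun \cite{NY}. The descent on the depth follows Moy and Prasad \cite{MP} and the exhaustion theorems of Kim \cite{Ki} and Fintzen \cite{Fi}. Theorem \ref{thm-geom} is a version of the geometric lemma of Bernstein and Zelevinsky \cite{BZ2}. Our method says nothing at the excluded levels, and it uses that $K$ has characteristic zero. It would be interesting to remove either restriction.

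The paper has four sections and an appendix. Section 1 concerns polar elements and their subgroups. In Section 2 we define the Jacquet functors and compute them on induced representations. Section 3 contains the descent on the depth. Section 4 gives the classification and its consequences for the double Iwahori subgroup and for Langlands parameters. An identity between modulus characters is proved in the appendix.

\vskip 1cm

\section{Polar Elements}

We begin with the notation, and then prove the facts about the loop algebra on which the later sections rest.

\vskip 5mm

Let $K$ be a finite extension of $\mathbb Q_p$, with absolute value $|\cdot|$ and a nontrivial additive character $\psi$, and let $F=K((t))$. Let $\bG$ be a split, almost simple, simply connected group over $K$, with split maximal torus $\bT$, root system $\Phi$ and dual Coxeter number $h^\vee$. We write $G$ for the affine Kac-Moody central extension of $\bG(F)$ by $K^\times$, and $T=\bT(K)\times K^\times$ for its maximal torus. Let $\fg$ be the Lie algebra of $\bG$ over $F$, and let $\langle X,Y\rangle\in K$ be the constant term of the Killing form. The adjoint action is written $gX$. The central extension splits uniquely over pro-unipotent subgroups, and $\exp$ takes values in $G$.

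Let $\cB$ be the building of $\bG(F)$ for the $t$-adic valuation. We give its apartment $\cA=X_*(\bT)\otimes\R$ the inner product
\[ (\lambda,\mu)=\frac1{2h^\vee}\sum_{\alpha\in\Phi}\alpha(\lambda)\alpha(\mu). \]
A point $x\in\cA$ grades $\fg$: a vector of weight $\alpha\in\Phi\cup\{0\}$ in $\mathrm{Lie}\,\bG(K)$, multiplied by $t^n$, has degree $\alpha(x)+n$. For a subspace $\fk$, we denote by $\fk_x(a)$, $\fk_{x,a}$ and $\fk_{x,a+}$ the sets of its elements all of whose terms have degree $=a$, $\ge a$ and $>a$. The stabilizer of $x$ is $G_x=G_x(0)\ltimes U_x$, where $U_x=\exp\fg_{x,0+}$ and $G_x(0)$ is the reductive group generated by $T$ and the root subgroups of degree zero.

The level one weight with finite part $x$ vanishes on the coroots of $G_x(0)$. Its absolute value is therefore a character $\Lambda_x:G_x\to\R_{>0}$, and
\[ \Lambda_x(\mu(z),z')=|z|^{(x,\mu)}|z'| \qquad (\mu\in X_*(\bT),\ z,z'\in K^\times). \]
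The affine Weyl group permutes these weights as it permutes the points $x$. Hence $\Lambda_x$, like $\fg_{x,a}$, is defined $G$-equivariantly for all $x\in\cB$.

\begin{Def}
An element $\eta\in\fg$ is a {\em monomial of order} $r>0$ if $\ad\eta$ is semisimple with eigenvalues in $\overline K\,t^{-r}$. A {\em polar element} is a finite sum $\xi=\sum_{r>0}\xi_r$ of commuting monomials $\xi_r$ of order $r$. We put
\[ \cB_\xi=\{x\in\cB:\ \xi_r\in\fg_{x,-r}\text{ for all }r\}. \]
The pair $(\xi,x)$ is {\em standard} if $x\in\cA$ and $\xi_r\in\fg_x(-r)$ for all $r$.
\end{Def}

The $\xi_r$ are determined by $\xi$. The order of a nonzero monomial lies in $\frac1{n_0}\Z$, where $n_0=(\dim\bG)!$. We denote by $M\subset G$ and $\fm\subset\fg$ the centralizers of $\xi$, and we put $M_x=M\cap G_x$.

In the next two lemmas we fix $x\in\cA$ and a finite set of commuting homogeneous monomials. We write $\fk$ and $D$ for their centralizers in $\fg$ and in $G_x(0)$.

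\begin{Lem}\label{lem-vinberg}
The group $D$ is reductive, possibly disconnected. Let $Y\in\fk_x(-r)$ with $r>0$.
\begin{enumerate}
\item The Jordan components $Y_s,Y_n$ lie in $\fk_x(-r)$, and $Y_s$ is a monomial of order $r$. Some cocharacter of $D/K^\times$ fixes $Y_s$ and gives $Y_n$ weight $2$.
\item Let $r$ be rational. The orbit $DY_s$ is closed. The elements of $\fk_x(-r)$ with a given characteristic polynomial on $\fg$ form finitely many $D$-orbits.
\end{enumerate}
\end{Lem}

\begin{proof}
Setting $t=1$ identifies $\bigoplus_{0\le a<1}\fk_x(a)$ with a reductive subalgebra of $\mathrm{Lie}\,\bG(K)$ graded by $\R/\Z$. After adjoining real powers of $t$, the operator $\ad Y$ is conjugate to $t^{-r}\ad Y(1)$. So (1) is the Jordan decomposition together with the Jacobson-Morozov theorem for graded Lie algebras. Part (2) follows from Vinberg's theorems \cite{Vi}, applied to the part graded by $(\Z+r\Z)/\Z$, and the finiteness of Galois cohomology over $K$.
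\end{proof}

\begin{Lem}\label{lem-slice}
Let $\eta\in\fk_x(-r)$ be a monomial, and let $\fk'$ and $\fk''$ be the kernel and the image of $\ad\eta$ on $\fk$. Every $X\in\eta+\fk_{x,-r+}$ can be written uniquely as
\[ X=\exp(Y)(\eta+Z),\qquad Y\in\fk''_{x,0+},\quad Z\in\fk'_{x,-r+}. \]
\begin{enumerate}
\item For each $a$, the homogeneous components $X(b)$ with $b\le a$, and the components $Y(b+r),Z(b)$ with $b\le a$, are polynomial functions of each other.
\item If the $\fk''$-part of $X$ lies in $\fg_{x,a}$, then $Y\in\fg_{x,a+r}$.
\item Suppose that the monomials defining $\fk$ are also homogeneous for $y\in\cA$, that $\eta\in\fg_y(-r)$ and that $X\in\fg_{y,-r}$. Then $Y\in\fg_{y,0}$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $a>-r$, the difference $X(a)-[Y(a+r),\eta]-Z(a)$ is a sum of iterated brackets of components $Y(b+r)$ with $\eta$ or with some $Z(b)$, where always $b<a$. Since $\ad\eta:\fk''_x(a+r)\to\fk''_x(a)$ is bijective, all the assertions follow by induction on $a$.
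\end{proof}

Let $(\xi,x)$ be standard, and let $L_x=L_{\xi,x}$ be the centralizer of $\xi$ in $G_x(0)$. Comparing leading terms gives $M_x=L_x\ltimes\exp\fm_{x,0+}$. Let $S$ be the identity component of $T\cap M$, and put $\fa_\xi=X_*(S/K^\times)\otimes\R\subset\cA$. We call $(\xi,x)$ {\em well placed} if $S$ is a maximal split torus of $L_x$. This can be arranged by conjugating with $G_x(0)$.

For $\lambda\in\fa_\xi$ the pair $(\xi,x+\lambda)$ is standard, and $L^\lambda=L_x\cap L_{x+\lambda}$ is the centralizer of $\lambda$ in each of the two groups. In particular, $(\xi,x+\lambda)$ is well placed if $(\xi,x)$ is.

\begin{Lem}\label{lem-standard}
Let $x,y\in\cB_\xi$.
\begin{enumerate}
\item For some $g\in G$, both $(g\xi,gx)$ and $(g\xi,gy)$ are standard.
\item If $(\xi,x)$ is well placed, then $\cB_\xi=M_x\cdot(x+\fa_\xi)$.
\item A $G_x$-orbit in $\cB$ meets $\cB_\xi$ in finitely many $M_x$-orbits.
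\end{enumerate}
\end{Lem}

\begin{proof}
(1) We may assume that $x,y\in\cA$. Let $z$ be their midpoint. Suppose that $\xi_a\in\fg_x(-a)\cap\fg_y(-a)$ for all $a>r$, and let $\fk$ be the centralizer of these elements. Let $\eta$ be the component of $\xi_r$ in $\fg_z(-r)$. The degree for $z$ is the average of the degrees for $x$ and $y$, so $\eta\in\fg_x(-r)\cap\fg_y(-r)$ and $\xi_r\in\eta+\fk_{z,-r+}$.

The minimal polynomial of $\ad\xi_r$ is $\prod(u-c_it^{-r})$ with distinct $c_i$. Taking leading terms, we see that it also annihilates $\ad\eta$, so $\eta$ is a monomial. Write $\xi_r=\exp(Y)(\eta+Z)$ by Lemma \ref{lem-slice} at $z$. As a difference of commuting monomials, $Z$ is a monomial of order $r$. Its eigenvalues have valuation $>-r$, so $Z=0$. By Lemma \ref{lem-slice}(3), $\exp Y$ fixes $x$ and $y$. We conjugate by $\exp(-Y)$ and pass to the next order.

(2) Take $g$ as in (1). Using the affine Weyl group we may assume that $gx=x$. Write $g=lu$ with $l\in G_x(0)$ and $u\in U_x$. Each $g\xi_r$ is homogeneous, so it equals $l\xi_r$, and thus $u\in M_x$. We have $gy=x+\lambda$ with $\lambda\in\fa_{l\xi}$. Some $l'\in L_x$ conjugates the real cocharacter $l^{-1}\lambda$ of $L_x/K^\times$ into $\fa_\xi$, and then $l'uy\in x+\fa_\xi$.

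(3) This follows from (2), since a $G_x$-orbit meets $\cA$ in a finite set.
\end{proof}

Put $\fg^0=\fm$. For $r>0$, let $\fg^r$ be the sum of the eigenspaces of $\ad\xi$ whose eigenvalues have valuation $-r$. These subspaces are mutually orthogonal. The centralizer of all $\xi_a$ with $a>r$ is $\bigoplus_{a\le r}\fg^a$, and $[\fg^a,\fg^r]\subset\fg^r$ for $a<r$. If $(\xi,x)$ is standard, each $\fg^r$ is graded, and $\ad\xi_r:\fg^r_x(b)\to\fg^r_x(b-r)$ is bijective. For $x\in\cB_\xi$ we define
\[ \fp_x=\bigoplus_{r>0}\fg^r_{x,r/2+},\qquad \fj_{x+}=\fm_{x,0+}\oplus\fp_x,\qquad \fj_x=\fm_{x,0+}\oplus\bigoplus_{r>0}\fg^r_{x,r/2}, \]
\[ J_{x+}=\exp\fj_{x+},\qquad J_x=\exp\fj_x,\qquad H_x=M_xJ_x. \]
We add a subscript $\xi$ when it is needed. The relations above give
\[ [\fj_x,\fj_x]\subset\fj_{x+},\qquad [\xi,\fj_x]\subset\fj_{x+}^\perp=\bigoplus_{r\ge0}\fg^r_{x,-r/2}. \]
So $\chi_\xi(\exp Y)=\psi(\langle\xi,Y\rangle)$ is an $H_x$-invariant character of $J_{x+}$.

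\begin{Lem}\label{lem-inter}
Let $x\in\cB_\xi$.
\begin{enumerate}
\item We have $\xi+\fj_{x+}^\perp=J_x\cdot(\xi+\fm_{x,0})$.
\item Let $y\in\cB_{\xi'}$ and $g\in G$. Suppose that $\chi_{\xi'}$ and $\chi_{g\xi}$ agree on $J_{\xi',y+}\cap gJ_{\xi,x+}g^{-1}$. Then $\xi'$ is conjugate to $\xi$. If $\xi'=\xi$, then $g\in J_yMJ_x$.
\item Let $\Omega$ be a compact subset of some $\fg_{x,-n}/\fg_{x,0}$. The set of $g\in G_x$ with $g\xi+\fg_{x,0}\in\Omega$ has relatively compact image in $G_x/H_x$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may assume that $(\xi,x)$ is standard.

(1) The left side is stable under $J_x$. Suppose that one of its elements $X$ lies in $\fk=\bigoplus_{a\le r}\fg^a$. Apply Lemma \ref{lem-slice} to $X-\sum_{a>r}\xi_a$ and $\eta=\xi_r$. By part (2) of that lemma, an element of $\exp\fg^r_{x,r/2}\subset J_x$ moves $X$ into $\bigoplus_{a<r}\fg^a$. Repeating this, we arrive in $\xi+\fm_{x,0}$.

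(2) The hypothesis says that $\xi'+\fj_{\xi',y+}^\perp$ and $g(\xi+\fj_{\xi,x+}^\perp)$ have a common element. An element $X\in\xi+\fm_{x,0}$ determines $\xi$: on a generalized eigenspace of $\ad X$, the operator $\ad\xi$ acts by the part of the eigenvalue with negative exponents. By (1) we get $u'\xi'=gu\xi$ for some $u'\in J_{\xi',y}$ and $u\in J_{\xi,x}$.

(3) Suppose that we have reduced to those $g$ which centralize all $\xi_a$ with $a>r$. Use Lemmas \ref{lem-vinberg} and \ref{lem-slice} for these monomials and $\eta=\xi_r$. Write $g=ul$ with $u\in\exp\fk_{x,0+}$ and $l\in D$. The component of $g\xi$ of degree $-r$ is $l\xi_r$. It is bounded, and $D\xi_r$ is closed. After multiplying $g$ on the left by an element of a fixed compact subset of $D$, and enlarging $\Omega$, we may thus assume that $l\xi_r=\xi_r$.

Then $g=\exp(Y)g'$, where $Y\in\fk''_{x,0+}$ and $g'$ centralizes all $\xi_a$ with $a\ge r$. By Lemma \ref{lem-slice}(1), the components of $Y$ of degree $<r$ are bounded. The other components can be removed by multiplying $g$ on the right by an element of $\exp\fk_{x,r}$; this group lies in $H_x$ and fixes $\xi$ modulo $\fg_{x,0}$. So we are reduced to $g'$. After the last order we have $g\in M_x$.
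\end{proof}

\vskip 1cm

\section{Jacquet Functors}

Here we recall the category of Gaitsgory and Kazhdan and attach an exact functor to each pair $(\xi,x)$. We find its right adjoint and compute the composition of the two.

\vskip 5mm

We fix a smooth character $\kappa$ of $K^\times$, called the {\em level}. In our normalization the critical level is $|\cdot|^{h^\vee}$. From now on we assume that
\[ \kappa\,|\cdot|^{-h^\vee}\ \text{ has infinite order.} \]
Then there is a homomorphism $|\cdot|_*:\C^\times\to\R_{>0}$, equal to the identity on $\R_{>0}$, such that
\[ |\kappa|_*=|\cdot|^c \qquad\text{with}\qquad s:=h^\vee-c\neq0. \]
We fix one, and we take the ordinary absolute value unless $\kappa|\cdot|^{-h^\vee}$ is unitary. Put $\kappa_0=\kappa|\cdot|^{-c}$. The representations of $\bG(F)$ itself are those of level $\kappa=1$, and for them $s=h^\vee$.

A {\em smooth} representation of $G_x$ is a complex vector space on which $G_x$ acts, with open stabilizers, through one of the locally compact groups $G_x/\exp\fg_{x,n}$. Let $\Rep_\kappa$ be the category of representations of $G$ on pro-vector spaces on which $K^\times$ acts by $\kappa$. We use the following properties; see \cite[\S\S2--3]{GK1} and \cite{GK2}.
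\begin{itemize}
\item The category is abelian and has filtered projective limits. These limits, as well as kernels and cokernels, are those of pro-vector spaces.
\item The restriction of an object to $G_x$ is a projective system of smooth representations.
\item For a smooth representation $\pi$ of $G_x$ of level $\kappa$, there is an object $\Ind\pi$ with $\Hom_G(V,\Ind\pi)=\Hom_{G_x}(V,\pi)$. It is the system of the spaces $\Gamma(Z,\pi)$ of locally constant sections of the homogeneous sheaf with fibre $\pi$, where $Z$ runs over the finite unions of Schubert varieties in $G/G_x$. The sets $Z$ are compact.
\end{itemize}
In \cite{GK1} induction is written for subgroups of $\bG(K[[t]])$; the construction is the same for every $G_x$.

A pro-vector space is {\em strict} if it can be written with surjective transition maps, or equivalently, if it satisfies the Mittag-Leffler condition. Quotients and extensions of strict objects are strict. A strict object with a countable index set is the same thing as a complete linearly topologized vector space with a countable base of neighbourhoods of zero.

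\begin{Def}
An {\em irreducible representation} of level $\kappa$ is a simple object of $\Rep_\kappa$ which is strict.
\end{Def}

Strictness only excludes objects that have no vectors. Indeed, a nonzero element $v$ of the projective limit of $V$ generates a nonzero strict subobject, given by the images of the span of $Gv$.

Let $\fn$ be an open $K$-subalgebra of some $\fg_{x,0+}$, and let $f\in\fg$ be orthogonal to $[\fn,\fn]$. We denote by $V_{\fn,f}$ the coinvariants of $V$ for the character $\exp Y\mapsto\psi(\langle f,Y\rangle)$ of $\exp\fn$. They are computed term by term and are exact in $V$, because a unipotent group over $K$ is a union of compact open subgroups.

\vskip 5mm

Let $(\xi,x)$ be standard. The form $\langle\xi,[Y,Y']\rangle$ is nondegenerate on
\[ W_x=\fj_x/\fj_{x+}=\bigoplus_{r>0}\fg^r_x(r/2), \]
and $\exp Y\mapsto(\overline Y,\langle\xi,Y\rangle)$ is a homomorphism from $J_x$ to the Heisenberg group of $W_x$. Let $\tL_x$ be the pullback to $L_x$ of the metaplectic extension of $Sp(W_x)$ by the eighth roots of unity, and let $\omega_x$ be the Heisenberg-Weil representation of $\tL_x\ltimes J_x$; see \cite{MVW,Ra}. By a representation of $\tL_x$ we always mean a smooth one on which $K^\times$ acts by $\kappa_0$, and the roots of unity act by the inverse of their action on $\omega_x$.

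We shift the grading by putting $\fg\langle d\rangle=\bigoplus_{r\ge0}\fg^r_x(d+r/2)$, and define a positive character of $L_x$ by
\[ \delta_x=\Lambda_x^c\prod_{0<d<1}|\det\fg\langle d\rangle|^{(1-2d)/4}. \]
By the Stone-von Neumann theorem, $E\mapsto\omega_x\otimes E\otimes\delta_x$ is an equivalence from representations of $\tL_x$ to smooth representations of $H_x=L_x\ltimes J_x$ of level $\kappa$ on which $J_{x+}$ acts by $\chi_\xi$.

The Levi factors of $M_x$ are conjugate under $\exp\fm_{x,0+}$, which acts on $\omega_x$ by scalars. So these constructions commute with conjugation, and by Lemma \ref{lem-standard} they extend to all $x\in\cB_\xi$, with $L_x=H_x/J_x$.

\begin{Def}
The {\em Jacquet functor} $R_x=R_{\xi,x}$, with values in projective systems of representations of $\tL_x$, is defined by
\[ V_{\fj_{x+},\xi}=\omega_x\otimes R_xV\otimes\delta_x. \]
For a representation $E$ of $\tL_x$, we put
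\[ \pi_E=\ind_{H_x}^{G_x}(\omega_x\otimes E\otimes\delta_x),\qquad I(\xi,x,E)=\Ind\pi_E, \]
where $\ind$ is unnormalized compact induction.
\end{Def}

The functor $R_x$ is exact, and $I(\xi,x,E)$ is strict.

\begin{Prop}\label{prop-adj}
We have $\Hom_G(V,I(\xi,x,E))=\Hom_{\tL_x}(R_xV,E)$.
\end{Prop}

\begin{proof}
By Frobenius reciprocity, it suffices to show that every smooth section of the homogeneous sheaf on $G_x/H_x$ has compact support. Such a section is fixed by the exponential of a lattice $\mathfrak c\subset\fg_{x,0+}/\fg_{x,n}$, with $n$ large. Let $\Omega$ be the dual lattice. If the section is nonzero at $gH_x$, then $\psi(\langle g\xi,\cdot\rangle)$ is trivial on $g\fj_{x+}\cap\mathfrak c$. Hence $g(\xi+\fj_{x+}^\perp)$ meets $\Omega$. By Lemma \ref{lem-inter}(1), $gu\xi+\fg_{x,0}\in\Omega$ for some $u\in J_x$. Now Lemma \ref{lem-inter}(3) applies.
\end{proof}

Next we compare two points. Let $(\xi,x)$ be well placed, let $\lambda\in\fa_\xi$ and put $y=x+\lambda$. We denote by $\theta_\lambda$ the restriction of $\Lambda_y/\Lambda_x$ to $L^\lambda$. Let $\fg\langle d,w\rangle$ be the part of $\fg\langle d\rangle$ of weight $w$ for $\lambda$. Its shifted degree for $y$ is $d+w$. We put
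\[ \fn_x=\bigoplus_{w>0}\fg\langle0,w\rangle,\qquad \fn_y=\bigoplus_{w<0}\fg\langle-w,w\rangle,\qquad \fq=\bigoplus_{d<0<d+w}\fg\langle d,w\rangle. \]
The following identity of characters of $L^\lambda$ is proved in the appendix:
\begin{equation}\label{eqn-modulus}
\delta_x\,|\det\fn_x|^{1/2}\,|\det\fq|=\delta_y\,|\det\fn_y|^{1/2}\,\theta_\lambda^s.
\end{equation}

We have $\fn_x=\mathrm{Lie}\,N_\lambda\oplus W_x^{>0}$ and $\fn_y=\mathrm{Lie}\,N_{-\lambda}\oplus W_y^{<0}$, where $L^\lambda N_\lambda\subset L_x$ and $L^\lambda N_{-\lambda}\subset L_y$ are the parabolic subgroups defined by $\lambda$ and $-\lambda$. The spaces $W_x$ and $W_y$ have the same part $W^0$ of weight zero. Let $\omega^0$ be its Heisenberg-Weil representation. The mixed Schr\"odinger model \cite[Ch.~2]{MVW} identifies the covers of $L^\lambda$ defined by $W_x$, $W^0$ and $W_y$, with the following two properties.
\begin{itemize}
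\item The coinvariants of $\omega_x$ for $W_x^{>0}$ are $\omega^0\otimes|\det W_x^{>0}|^{1/2}$, and $N_\lambda$ acts trivially on them.
\item On $\tL^\lambda N_{-\lambda}J_y$, the representation $\omega_y$ is compactly induced from the representation $\omega^0\otimes|\det W_y^{<0}|^{1/2}$ of the subgroup corresponding to $W^0\oplus W_y^{<0}$.
\end{itemize}
Let $r_\lambda$ be the normalized Jacquet functor from $\tL_x$ to $\tL^\lambda$ along $N_\lambda$. Let $i_{-\lambda}$ be normalized induction from $\tL^\lambda$ to $\tL_y$ along $N_{-\lambda}$. The Lie algebra of $H_x\cap J_{y+}$ is $\fn_x\oplus(\fj_{x+}\cap\fj_{y+})$, and $\xi$ is orthogonal to $\fn_x$. Therefore
\begin{equation}\label{eqn-restrict}
(\omega_x\otimes E\otimes\delta_x)_{H_x\cap J_{y+},\chi_\xi}=\omega^0\otimes r_\lambda E\otimes\delta_x|\det\fn_x|^{1/2}.
\end{equation}

\begin{Prop}\label{prop-trans}
For all $\lambda$ in a neighbourhood of $0$ in $\fa_\xi$, we have $L_{x+\lambda}=L^\lambda$ and
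\[ R_{x+\lambda}V=r_\lambda(R_xV)\otimes\theta_\lambda^s. \]
\end{Prop}

\begin{proof}
For small $\lambda$ we have $G_y\subset G_x$, $J_{x+}\subset J_{y+}\subset H_x$ and $\fn_y=\fq=0$. So the formula follows from (\ref{eqn-restrict}) and (\ref{eqn-modulus}).
\end{proof}

\begin{Thm}\label{thm-geom}
Let $x\in\cB_\xi$ and $y\in\cB_{\xi'}$, and let $E$ be a representation of $\tL_{\xi,x}$. Let $Z\subset G/G_x=Gx$ be a $G_y$-stable finite union of Schubert varieties.
\begin{enumerate}
\item If $\xi'$ is not conjugate to $\xi$, then $R_{\xi',y}\Gamma(Z,\pi_E)=0$.
\item If $\xi'=\xi$, then $R_y\Gamma(Z,\pi_E)$ has a finite filtration with one quotient for each double coset $H_ymH_x$ such that $m\in M$ and $mx\in Z$. This quotient is
\[ i_{-\lambda}\bigl(r_\lambda(mE)\otimes\theta_\lambda^s\bigr). \]
Here $mE$ is the transport of $E$ to $mx$, and we have conjugated so that $(\xi,mx)$ is well placed and $y=mx+\lambda$.
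\end{enumerate}
\end{Thm}

\begin{proof}
Put $\rho=\omega_x\otimes E\otimes\delta_x$, and let $\widetilde Z$ be the preimage of $Z$ in $G/H_x$. Then $\Gamma(Z,\pi_E)$ is the space of compactly supported sections over $\widetilde Z$ of the homogeneous sheaf with fibre $\rho$. The space $\widetilde Z$ is an open and closed set of $K$-points of a variety, on which $G_y$ acts algebraically through a finite-dimensional quotient.

Consider the sections over a locally closed subset stable under $J_{\xi',y+}$. By \cite[6.9 and 6.15]{BZ1}, their coinvariants vanish unless the subset contains a point $gH_x$ for which the two characters of Lemma \ref{lem-inter}(2) agree. This proves (1). In case (2), only the $H_y$-orbits of the points $mH_x$ with $m\in M$ can contribute. They are locally closed, and by Lemma \ref{lem-standard}(3) there are finitely many of them in $\widetilde Z$. So we can filter $\widetilde Z$ by closed $H_y$-stable subsets in such a way that each of these orbits is a stratum.

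To compute the contribution of one orbit, we replace $x$ by $mx$ and conjugate as in the statement. The sections over the orbit form $\ind_{H_x\cap H_y}^{H_y}\rho$. We have $\fq=\fj_{y+}/(\fj_{y+}\cap\mathrm{Lie}\,H_x)$, so integration over $J_{y+}$ identifies their coinvariants with
\[ \ind_Q^{H_y}\bigl(\rho_{H_x\cap J_{y+},\chi_\xi}\otimes|\det\fq|\bigr),\qquad Q=(H_x\cap H_y)J_{y+}. \]
The group $G_x\cap G_y$ is the semidirect product of $G_x(0)\cap G_y(0)$ and a pro-unipotent group. An element of $H_x\cap H_y$ has image in $L^\lambda N_\lambda\subset G_x(0)$, so its first component lies in $L^\lambda$. Thus $H_x\cap H_y$ is the product of $L^\lambda$ and a pro-unipotent group, which is determined by its Lie algebra. It follows that
\[ Q/J_{y+}=L^\lambda N_{-\lambda}\ltimes(W^0\oplus W_y^{<0}). \]
By (\ref{eqn-restrict}) and (\ref{eqn-modulus}), the inducing representation is
\[ \omega^0\otimes r_\lambda E\otimes\theta_\lambda^s\,\delta_y\,|\det\fn_y|^{1/2}, \]
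with $\exp\fn_y$ acting trivially. Inducing first to $L^\lambda N_{-\lambda}J_y$ and then to $H_y$, we obtain $\omega_y\otimes i_{-\lambda}(r_\lambda E\otimes\theta_\lambda^s)\otimes\delta_y$.
\end{proof}

For $y=x$, the double coset $H_x$ gives the quotient $R_x\pi_E=E$. The resulting map $R_xI(\xi,x,E)\to E$ is the adjunction map of Proposition \ref{prop-adj}. All other double cosets have $mx\ne x$.

\vskip 1cm

\section{Descent on the Depth}

In this section we express the coinvariants for deep congruence subgroups through the functors $R_{\xi,x}$. This has two consequences. Every nonzero strict object has a nonzero Jacquet module, and the subobjects of our induced representations are strict.

\vskip 5mm

By a {\em triple} $(\xi,x,r)$ we mean a standard pair and a real number $r\ge0$ such that $\xi_a=0$ for all $a\le r$. We put
\[ V[\xi,x,r]=V_{\fm_{x,r+}\oplus\fp_x,\ \xi}. \]
Thus $V[0,x,r]$ is the space of coinvariants for $\exp\fg_{x,r+}$, while $V[\xi,x,0]=\omega_x\otimes R_xV\otimes\delta_x$.

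Let $r>0$. After a twist by $\chi_\xi^{-1}$, the group $\exp\fm_{x,r}$ acts on $V[\xi,x,r]$ through the vector space $\fm_x(r)$. Hence each term of $V[\xi,x,r]$ is the space of compactly supported sections of an $L_x$-equivariant sheaf on the dual space $\fm_x(-r)$. The stalk at $Y$ is
\[ V[\xi,x,r]_Y=V_{\fm_{x,r}\oplus\fp_x,\ \xi+Y}. \]

\begin{Lem}\label{lem-descent}
There is an integer $n_1$, depending only on $\bG$, with the following property. Let $(\xi,x,r)$ be a triple with $r>0$, and let $Y\in\fm_x(-r)$. Then there are a vector space $\Omega$ and a triple $(\xi',x',r')$ such that
\begin{enumerate}
\item $\xi'$ is conjugate to $\xi+Y_s$, and $r'<r$, and $r'\in\frac1{n_1}\Z$;
\item for every $V\in\Rep_\kappa$, the stalk $V[\xi,x,r]_Y$ is a quotient of $\Omega\otimes V[\xi',x',r']$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $\eta=Y_s$ and $\xi'=\xi+\eta$. After conjugating by $G_x(0)$, we may assume that the cocharacter $\lambda$ of Lemma \ref{lem-vinberg}(1) lies in $\cA$. Let $y=x+\varepsilon\lambda$ with $\varepsilon>0$ small. Both $(\xi,y)$ and $(\xi',y)$ are standard. In what follows, $\fm$, $\fp$ and $W$ refer to $\xi$.

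{\em Step 1.} The space $\fm_{y,r}$ is the sum of $\fm_{x,r+}$ and the part of $\fm_x(r)$ of nonnegative weight. So it is orthogonal to $Y_n$, and $V[\xi,x,r]_Y$ is a quotient of $V_1=V_{\fm_{y,r}\oplus\fp_x,\ \xi'}$.

{\em Step 2.} The group with Lie algebra $\fm_{y,r}\oplus\bigoplus_{a>0}\fg^a_{x,a/2}$ acts on $V_1$. All orders of $\xi$ exceed $r$, so $\eta$ is orthogonal to the brackets in this algebra. The action is therefore through the Heisenberg group of $W_x$, and $V_1$ is a multiple of $\omega_x$. Since $\fp_y=\fp_x\oplus W_x^{>0}$, the mixed model gives
\[ V_1\cong C_c^\infty(W_x^{<0})\otimes V_2,\qquad V_2=V_{\fm_{y,r}\oplus\fp_y,\ \xi'}. \]

{\em Step 3.} The group $\exp\fm_{y,0+}$ acts on $V_2$. After a twist by $\chi_\xi^{-1}$, its subgroup $\exp\fm_{y,r/2+}$ acts through the vector space $\fm_{y,r/2+}/\fm_{y,r+}$. So the terms of $V_2$ come from equivariant sheaves on $X=(\eta+\fm_{y,-r+})/\fm_{y,-r/2}$. Let $\fm'$ and $\fm''$ be the kernel and the image of $\ad\eta$ on $\fm$. Let $X_0\subset X$ be the image of $\eta+\fm'_{y,-r+}$, and put $A=\bigoplus_{0<a<r/2}\fm''_y(a)$.

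By Lemma \ref{lem-slice}, conjugation by exponentials gives a homeomorphism $A\times X_0\to X$. Restricting a sheaf to $X_0$ means taking coinvariants for $\fm''_{y,r/2+}$. For $r''$ slightly smaller than $r$ we have $\fm'_{y,r}=\fm'_{y,r''+}$, and hence
\[ V_2\cong C_c^\infty(A)\otimes V[\xi',y,r'']. \]

{\em Step 4.} Divide the space of pairs $(z,b)\in\cA\times\R$ into cells by the hyperplanes
\[ \alpha(z)-b\in\Z\quad(\alpha\in\Phi\cup\{0\}),\qquad \alpha(z)\in\tfrac1{2n_0}\Z\quad(\alpha\in\Phi). \]
The cells are bounded, and the last coordinates of all vertices lie in some $\frac1{n_1}\Z$. Choose a vertex $(x',r')$ of the cell containing $(y,r'')$, with $0\le r'\le r''$. An equality of this form that holds on the cell holds at the vertex, so $(\xi',x')$ is standard. A strict inequality that holds at the vertex holds on the cell. So the subalgebra defining $V[\xi',x',r']$ is contained in the one defining $V[\xi',y,r'']$, and the latter object is a quotient of the former.
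\end{proof}

\begin{Prop}\label{prop-exist}
Let $V$ be strict and nonzero. Then $R_{\xi',x'}V\ne0$ for some pair $(\xi',x')$. If $V[\xi,x,r]_Y\ne0$, the pair can be chosen so that $\xi'_r$ is conjugate to $Y_s$.
\end{Prop}

\begin{proof}
We have $V[0,0,r]\neq0$ for large $r$. If $V[\xi,x,r]\ne0$ and $r>0$, then some term has a nonzero stalk at some $Y$. The transition maps are surjective, so $V[\xi,x,r]_Y\ne0$. Lemma \ref{lem-descent} then gives $V[\xi',x',r']\neq0$. After finitely many steps we reach $r'=0$. The later steps add only monomials of order $<r$.
\end{proof}

\begin{Prop}\label{prop-strict}
If $E$ has finite length, every subobject $V$ of $I(\xi,x,E)$ is strict.
\end{Prop}

\begin{proof}
We prove by induction on $r\in\frac1{n_1}\Z$ that $V[\xi',y,r]$ is strict for every triple $(\xi',y,r)$. We may take the terms of $V$ to be $G_y$-subrepresentations of the spaces $\Gamma(Z,\pi_E)$.

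For $r=0$, the terms of $R_{\xi',y}V$ have finite length by Theorem \ref{thm-geom}. So the Mittag-Leffler condition holds.

Let $r>0$, and suppose that a term of $V[\xi',y,r]$ has a nonzero stalk at $Y$. Then the strict object $I(\xi,x,E)$ also has a nonzero stalk there. By Proposition \ref{prop-exist} and Theorem \ref{thm-geom}(1), $Y_s$ is conjugate to $\xi_r$. Hence all the terms are supported on one closed set, which is a finite union of $L_{\xi',y}$-orbits by Lemma \ref{lem-vinberg}(2). So $V[\xi',y,r]$ has a finite filtration whose quotients are compactly induced from stalks. The stalks are strict by Lemma \ref{lem-descent} and the induction hypothesis. Compact induction is exact, so $V[\xi',y,r]$ is strict.

Finally, a given term $V_i$ of $V$ is fixed by $\exp\fg_{0,r+}$ for some integer $r$. The maps $V_j\to V_i$ factor through the terms of $V[0,0,r]$, so their images stabilize.
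\end{proof}

\vskip 1cm

\section{The Classification}

We now prove the main theorem. Afterwards we apply it to the double Iwahori subgroup and to Langlands parameters.

\vskip 5mm

We use the theory of cuspidal support and of the Bernstein center \cite{BZ2,BD}, which is valid for finite central extensions \cite{FP,KS}. For a disconnected group, we apply it to the identity component.

Let $(\xi,x)$ be well placed, and let $\sigma$ be an irreducible representation of $\tL_x$ or of $\tL^\lambda$. Its cuspidal support is represented by a representation of a Levi subgroup containing $S$. Applying $|\cdot|_*$ to the central character of that representation, we get a character which extends uniquely to a positive character of the Levi subgroup. It is trivial on $K^\times$, so on $S$ it has the form $\mu(z)\mapsto|z|^{(e,\mu)}$ with $e\in\fa_\xi$. We put
\[ \|\sigma\|=|e|, \qquad\text{and}\qquad e_\lambda(\sigma)=(e,\lambda)\ \text{ in the case of }\tL^\lambda. \]
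These numbers do not depend on the choices and are invariant under conjugation. The functors $r_\lambda$ and $i_{-\lambda}$ preserve finite length and the norms of irreducible subquotients. For $\tL^\lambda$ we have
\begin{equation}\label{eqn-norm}
\|\sigma\otimes\theta_\lambda^s\|^2=\|\sigma\|^2+2s\,e_\lambda(\sigma)+s^2|\lambda|^2.
\end{equation}

We call an irreducible smooth subquotient a {\em constituent}. A constituent of a projective system is a constituent of one of its terms. The converse holds if the transition maps are surjective.

\begin{Def}
An irreducible representation $\tau$ of $\tL_x$ is {\em $s$-tempered} if $s\,e_\lambda(\sigma)\ge0$ for every $\lambda\in\fa_\xi$ and every constituent $\sigma$ of $r_\lambda\tau$. A {\em Langlands datum} $(\xi,x,\tau)$ consists of a polar element $\xi$, a point $x\in\cB_\xi$ and an $s$-tempered irreducible representation $\tau$ of $\tL_{\xi,x}$, taken up to isomorphism.
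\end{Def}

Suppose that $|\cdot|_*$ is the ordinary absolute value. For $s>0$, and in particular for $\bG(F)$ itself, the condition is Casselman's criterion: it says that $\tau$ is tempered. For $s<0$ it says that $\tau$ is anti-tempered.

\begin{Lem}\label{lem-essential}
Let $\tau$ be a constituent of a representation $N$ of $\tL_x$. Then $N$ has a quotient $E$ which contains $\tau$ and is a union of representations of finite length, all of whose constituents have the same cuspidal support as $\tau$ up to $L_x$-conjugacy.
\end{Lem}

\begin{proof}
By Zorn's lemma, some quotient $E$ is an essential extension of $\tau$. Let $\mathfrak Z$ be the ring of $L_x$-invariants in the Bernstein center of the identity component. A finitely generated $E_1\subset E$ is noetherian and admissible over $\mathfrak Z$. If $z\in\mathfrak Z$ kills $\tau$, then for large $n$ the kernel and the image of $z^n$ on $E_1$ meet in zero. Since $\tau$ is essential, $z^nE_1=0$. So $E_1$ is admissible and finitely generated, and its constituents have the required cuspidal support.
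\end{proof}

\begin{Lem}\label{lem-increase}
Let $E$ be a union of representations of $\tL_x$ of finite length whose constituents are $s$-tempered of norm $a$. A constituent $\sigma$ of the quotient attached to $m$ in Theorem \ref{thm-geom} satisfies
\[ \|\sigma\|^2\ge a^2+s^2\dist(y,mx)^2. \]
In particular, the constituents of the kernel of $R_xI(\xi,x,E)\to E$ have norm $>a$.
\end{Lem}

\begin{proof}
This follows from (\ref{eqn-norm}), since $|\lambda|=\dist(y,mx)$ and $s\ne0$.
\end{proof}

\begin{Thm}\label{thm-main}
Assume that $\kappa|\cdot|^{-h^\vee}$ has infinite order.
\begin{enumerate}
\item For every Langlands datum, $I(\xi,x,\tau)$ has a smallest nonzero subobject $V(\xi,x,\tau)$. It is an irreducible representation, given by a countable strict system.
\item Two representations $V(\xi,x,\tau)$ and $V(\xi',x',\tau')$ are isomorphic if and only if the data are conjugate under $G$.
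\item Every irreducible representation of $G$ of level $\kappa$ is isomorphic to some $V(\xi,x,\tau)$.
\end{enumerate}
\end{Thm}

\begin{proof}
(1) Let $V'$ be a nonzero subobject. By Proposition \ref{prop-adj}, the map $R_xV'\to\tau$ is nonzero, hence onto. If two nonzero subobjects $V',V''$ met in zero, the kernel of $R_x(V'\oplus V'')\to\tau$ would have $\tau$ as a quotient. This contradicts Lemma \ref{lem-increase}.

So the nonzero subobjects form a filtered family. Let $V$ be its projective limit. The map $V\to\pi_\tau$ is nonzero, because $\Hom(V,\pi_\tau)$ is the inductive limit of the spaces $\Hom(V',\pi_\tau)$. Thus $V$ is the smallest nonzero subobject, and it is simple. It is strict by Proposition \ref{prop-strict}. Hence it is the countable system of its images in the spaces $\Gamma(Z,\pi_\tau)$.

(2) Conjugate data give isomorphic representations. Conversely, suppose that the representations are isomorphic. Then $\tau'$ is a constituent of $R_{\xi',x'}I(\xi,x,\tau)$. By Theorem \ref{thm-geom} we may assume that $\xi'=\xi$, and $\tau'$ occurs in the quotient attached to some $m\in M$. Lemma \ref{lem-increase} gives
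\[ \|\tau'\|^2\ge\|\tau\|^2+s^2\dist(x',mx)^2. \]
By symmetry $\|\tau\|\ge\|\tau'\|$. So $x'=mx$, and the quotient in question is $m\tau$. Hence $\tau'\cong m\tau$.

(3) Let $V$ be irreducible. By Proposition \ref{prop-exist}, there is a well placed pair $(\xi,x)$ such that $R_xV$ has a constituent $\tau_0$. Choose a quotient $E_0\supset\tau_0$ of $R_xV$ as in Lemma \ref{lem-essential}. By Proposition \ref{prop-adj}, $V$ embeds in $I(\xi,x,E_0)$.

Let $y\in\cB_\xi$. By Theorem \ref{thm-geom}, the terms of $R_yV$ are unions of representations of finite length. Every constituent $\tau$ has norm $|e+s\lambda|$, where $|\lambda|=\dist(y,mx)$ for some $m\in M$, and $|e|=\|\tau_0\|$. In particular,
\begin{equation}\label{eqn-bound}
|s|\dist(y,mx)\le\|\tau\|+\|\tau_0\|.
\end{equation}
Only finitely many double cosets have $mx$ within a given distance of $y$, and each allows finitely many $e$. So there is a least norm $d(y)$ of a constituent of $R_yV$. We put $d(y)=\infty$ if $R_yV=0$.

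We claim that $d$ attains its minimum on $\cB_\xi$. It is $M$-invariant, and $d(x)\le\|\tau_0\|$. By (\ref{eqn-bound}) and Lemma \ref{lem-standard}(2), every $y$ with $d(y)\le\|\tau_0\|$ is $M$-conjugate to a point of the closed ball of radius $2\|\tau_0\|/|s|$ about $x$ in $x+\fa_\xi$. For $y\in x+\fa_\xi$ and small $\lambda$, Proposition \ref{prop-trans} gives $d(y+\lambda)\ge d(y)-|s||\lambda|$. So $d$ is lower semicontinuous on this compact ball, and the claim follows.

Let $y\in x+\fa_\xi$ be a point where $d$ is minimal, and let $\tau$ be any constituent of $R_yV$ of norm $d(y)$. Let $\lambda\in\fa_\xi$, and let $\sigma$ be a constituent of $r_\lambda\tau$. For small $\varepsilon>0$, the representation $\sigma\otimes\theta_{\varepsilon\lambda}^s$ is a constituent of $R_{y+\varepsilon\lambda}V$. By minimality and (\ref{eqn-norm}),
\[ 2\varepsilon s\,e_\lambda(\sigma)+\varepsilon^2s^2|\lambda|^2\ge0. \]
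Letting $\varepsilon$ tend to $0$, we see that $\tau$ is $s$-tempered.

It remains to show that $\tau$ is a quotient of $R_yV$. Choose a quotient $E\supset\tau$ of $R_yV$ as in Lemma \ref{lem-essential}. Its constituents have norm $d(y)$, so they are all $s$-tempered. If $E\ne\tau$, then $V$ embeds in $I(\xi,y,E/\tau)$. By Lemma \ref{lem-increase}, the kernel of $R_yV\to E/\tau$ then has only constituents of norm $>d(y)$. This is impossible, because the kernel maps onto $\tau$. So $E=\tau$, and $V$ embeds in $I(\xi,y,\tau)$. Therefore $V\cong V(\xi,y,\tau)$.
\end{proof}

\vskip 5mm

We say that $V$ has {\em depth zero} if $V_{U_x}\ne0$ for some $x$. By Theorem \ref{thm-geom}, $V(\xi,x,\tau)$ has depth zero exactly when $\xi=0$. In this case $L_x=G_x(0)$ and the cover is trivial. So the irreducible representations of depth zero correspond bijectively to the pairs $(x,\tau)$, where $x$ lies in the closed fundamental alcove $\overline C$ and $\tau$ is an $s$-tempered representation of $G_x(0)$.

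\begin{Rmk}
Let $\bG=SL_2$ and $\kappa=1$, and use the positive root as a coordinate on $\cA$. The data with $\xi=0$ are the unitary characters of $K^\times$ for $0<x<1$, and the irreducible tempered representations of $SL_2(K)$ for $x=0$ and $x=1$. The trivial representation has $x=\frac12$ and $\tau=1$. If $\xi\ne0$, its centralizer is a torus and $\tau$ is a unitary character. Modulo $M$, the point $x$ runs over a circle if this torus is split, and it is unique otherwise.
\end{Rmk}

Let $O=O_K+tK[[t]]$ be the ring of integers for the rank two valuation of $F$, and let $I\subset\bG(O)$ be the double Iwahori subgroup of \cite{Le}. It is the preimage in $\bG(K[[t]])$ of an Iwahori subgroup $I_K$ of $\bG(K)$. We regard it as a subgroup of $G$.

\begin{Cor}\label{cor-iwahori}
Let $\kappa$ be unramified. The $I$-coinvariants of $V=V(\xi,x,\tau)$ are nonzero if and only if $\xi=0$ and $\tau$ has a nonzero vector fixed by an Iwahori subgroup of $G_x(0)$.
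\end{Cor}

\begin{proof}
We have $V_I=(V_{U_0})_{I_K}$. So $V_I\neq0$ if and only if $R_{0,0}V$ has a constituent with an Iwahori-fixed vector. An irreducible representation has such a vector if and only if its Jacquet module for a Borel subgroup has an unramified constituent \cite{Bo}. For $y$ in the open alcove, $R_{0,y}V$ is independent of $y$ up to an unramified twist. Proposition \ref{prop-trans} now shows that the existence of a constituent of $R_{0,y}V$ with an Iwahori-fixed vector does not depend on $y\in\overline C$.

If $\xi=0$, we may take $x\in\overline C$, and the choice $y=x$ shows that the condition is sufficient. Theorem \ref{thm-geom}, with $y$ in the open alcove, shows that it is necessary.
\end{proof}

\begin{Rmk}
By \cite{Bo}, the functor $V\mapsto V_I$ is isomorphic to the functor of coinvariants for the preimage of $\bT(O_K)\mathbf N(K)$, where $\mathbf N$ is a maximal unipotent subgroup. The endomorphisms of the latter functor form Kapranov's version of the double affine Hecke algebra \cite{GK2}. So Corollary \ref{cor-iwahori} is a counterpart, for the group, of Vasserot's classification \cite{Va}. We have not used the truncated convolution product of \cite{Le}. As defined there it is not associative, since its element $\phi_0$ is invertible and annihilates $\mathcal H_-$.
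\end{Rmk}

Finally, let $\check G$ be the complex Kac-Moody group whose root datum is dual to that of $G$. It has a character $\epsilon$ dual to the inclusion $K^\times\subset T$. For $x\in\overline C$, the dual group $\check G_x$ of $G_x(0)$ is a standard Levi subgroup of $\check G$. We write $\Lambda_x=|\nu_x|$ and regard $\nu_x$ as a real cocharacter of the dual torus $\check T$.

By a {\em parameter of level $\kappa$} we mean a homomorphism $\varphi:W_K\times SL_2(\C)\to\check G$ which is conjugate to a Langlands parameter of one of the groups $G_x(0)$, and for which $\epsilon\circ\varphi$ corresponds to $\kappa|\cdot|^{-h^\vee}$.

\begin{Cor}
Let $|\kappa|=|\cdot|^c$ with $c<h^\vee$. Suppose that for each $G_x(0)$ we are given a tempered local Langlands correspondence, that is, a surjection $\tau\mapsto\varphi_\tau$ with finite fibres onto the classes of bounded parameters, compatible with central characters. Then
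\[ V(0,x,\tau)\longmapsto\varphi_\tau\cdot\nu_x(|\cdot|^{-s}) \]
is a surjection from the irreducible representations of depth zero onto the $\check G$-conjugacy classes of parameters of level $\kappa$. Each fibre is in bijection with a tempered $L$-packet of one $G_x(0)$.
\end{Cor}

\begin{proof}
We argue as in \cite{SZ}. The polar decomposition of a Frobenius element gives $\varphi=\varphi_0\cdot\nu(|\cdot|)$, where $\varphi_0$ is bounded on $W_K$ and $\nu$ is a real cocharacter commuting with $\varphi_0$. This decomposition is determined by the adjoint action, so it commutes with conjugation in $\check G$. We may assume that $\nu$ has values in $\check T$. It has level $-s\ne0$. The $\nu_x$ with $x\in\overline C$ are the dominant elements of level one, so exactly one conjugate of $\nu$ under the affine Weyl group has the form $-s\nu_x$.

By the Bruhat decomposition, elements of $\check T$ that are conjugate in $\check G$ are conjugate under the Weyl group, and the centralizer of $\nu_x$ is $\check G_x$. Hence the classes of parameters of level $\kappa$ correspond bijectively to the pairs consisting of $x\in\overline C$ and a $\check G_x$-class of bounded parameters $\varphi_0$ with $\epsilon\circ\varphi_0=\kappa_0$. The assertion now follows from Theorem \ref{thm-main}.
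\end{proof}

\vskip 1cm

\section*{Appendix}

We prove the identity (\ref{eqn-modulus}). Fix $l\in L^\lambda$, and let $\Delta(d,w)$ be the logarithm of the absolute value of its determinant on $\fg\langle d,w\rangle$. Multiplication by $t$ raises $d$ by $1$. The forms $\langle Y,Y'\rangle$ on $\fm$ and $\langle[\xi_r,Y],Y'\rangle$ on $\fg^r$ give an invariant perfect pairing of $\fg\langle d,w\rangle$ with $\fg\langle-d,-w\rangle$. Hence
\[ \Delta(d+1,w)=\Delta(d,w),\qquad \Delta(-d,-w)=-\Delta(d,w). \]
Let $\beta(u)=u-\lfloor u\rfloor-\frac12$ for $u\notin\Z$, and $\beta(u)=0$ for $u\in\Z$. We write $\sum'$ for the finite sum over $d\in\R/\Z$ and $w\in\R$.

\begin{enumerate}
\item By the definition of $\delta_x$ and $\delta_y$,
\[ \log(\delta_x/\delta_y)=-c\log\theta_\lambda-\tfrac12\sum\nolimits'\bigl(\beta(d)-\beta(d+w)\bigr)\Delta(d,w). \]

\item The logarithm of $|\det\fn_x|^{1/2}\,|\det\fq|\,|\det\fn_y|^{-1/2}$ is
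\[ \sum_{w>0}\Bigl(\tfrac12\Delta(0,w)+\sum_{-w<d<0}\Delta(d,w)+\tfrac12\Delta(-w,w)\Bigr). \]
The number of points of $d+\Z$ in $[-w,0]$, with the endpoints counted with weight $\frac12$, is $w+\beta(d)-\beta(d+w)$. This expression is odd in $(d,w)$ and vanishes for $w=0$. So the sum equals
\[ \tfrac12\sum\nolimits'\bigl(w+\beta(d)-\beta(d+w)\bigr)\Delta(d,w). \]

\item A $K$-basis of $\bigoplus_{0\le d<1}\fg\langle d,w\rangle$ is an $F$-basis of the part of $\fg$ of weight $w$. So for $l\in S$ with image $\mu(z)$ in $\bT(K)$,
\[ \tfrac12\sum\nolimits'w\,\Delta(d,w)=\tfrac12\sum_{\alpha\in\Phi}\alpha(\lambda)\alpha(\mu)\log|z|=h^\vee\log\theta_\lambda(l). \]
A positive character of $L^\lambda$ is determined by its restriction to the maximal split torus $S$. Hence the two outer terms are equal for every $l$.
\end{enumerate}
Adding (1) and (2) and using (3), we get $(h^\vee-c)\log\theta_\lambda=s\log\theta_\lambda$. This is (\ref{eqn-modulus}).

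\end{document}
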